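\documentclass[leqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Cat}{\mathcal{C}}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem*{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem*{question}{Question}

\title[Bounded minimal hypersurfaces]{Complete bounded minimal hypersurfaces whose curvature grows polynomially}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53A10; Secondary 53C42, 58J65}

\begin{document}
\begin{abstract}
For all $n\ge3$ and $\eta>0$, we construct a complete bounded minimal hypersurface in $\R^{n+1}$ whose second fundamental form is $O(r^{2+\eta})$ and whose volume growth is $\exp O(r^{2+\eta})$, where $r$ is the intrinsic distance. It follows that the Gaussian volume condition, under which Calabi's unboundedness conjecture is known to hold, has the best possible exponent. We also show that the second fundamental form of a bounded example cannot be $O(r^p)$ with $p<1+1/n$.
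\end{abstract}
\maketitle

\section{Introduction}
A minimal immersion $X\colon M^n\to\R^{n+1}$ satisfies $\Delta|X|^2=2n$, and so $M$ cannot be closed. Calabi \cite{Ca} conjectured that $X$ is unbounded whenever it is complete. For $n=2$ this was disproved by Nadirashvili \cite{N}. Yau \cite{Y} then asked for the asymptotic geometry of the bounded examples, and in particular how fast their curvature grows.

Let $r$ be the intrinsic distance from a fixed point, $B_r$ the corresponding ball, and $A$ the second fundamental form. Two growth conditions are known to imply Calabi's conjecture in every dimension. The first is $|A|=O(r)$, under which the Omori--Yau maximum principle holds (cf.\ \cite{PRS2}). The second is
\begin{equation}\label{eq:gauss}
\log\Vol B_r=O(r^2).
\end{equation}
Both can be relaxed by a logarithm (see Remark \ref{rem:vol} for the latter). Embedded hypersurfaces of bounded curvature are studied in \cite{AM}. Calabi's conjectures for hypersurfaces are also the subject of the recent preprint \cite{CH}, and we claim no priority for the mere existence of bounded examples with $n\ge3$. However, we know of no such example whose curvature or volume has been estimated. We are interested in how close to the above conditions a bounded example can come, and we prove the following.

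\begin{introtheorem}
Let $n\ge3$, and let $\kappa\colon[0,\infty)\to(0,\infty)$ be a continuous nondecreasing function with $\int_0^\infty\kappa^{-1/2}\,dr<\infty$. Then there is a simply connected complete minimal immersion $X\colon M^n\to\R^{n+1}$ with bounded image such that
\[
|A|\le\kappa(r),\qquad
\log\Vol B_r\le C(1+r)\,\kappa(r)^{1/2}\log(2+\kappa(r))
\]
for some constant $C$.
\end{introtheorem}

In particular, for each $\eta>0$ there is a bounded example with
\[
|A|=O\bigl(r^2(\log r)^{2+\eta}\bigr),\qquad
\log\Vol B_r=O\bigl(r^2(\log r)^{2+\eta}\bigr).
\]
This settles the volume exponent for every $n\ge3$: \emph{a complete bounded minimal hypersurface with $\log\Vol B_r=O(r^q)$ exists if and only if $q>2$}. For the curvature our answer is not complete. Proposition \ref{prop:lower} raises the Omori--Yau exponent from $1$ to any $p<1+1/n$. The critical exponent thus lies in $[1+1/n,2]$, but we do not determine it.

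Our hypersurface is an infinite tree of almost round spheres joined by catenoidal necks of size about $\rho^2$. On at least every second sphere, the outgoing necks are kept at distance about $\rho$ from the incoming one. As in \cite{N}, length $\rho$ is then gained at the cost of $\rho^2$ in radius. This arrangement tilts some of the necks, and the remaining spheres serve to reduce the tilt. The use of sums of Green functions to model a sheet with many necks follows Kapouleas \cite{K}. The matching across a neck is a variant of the method of Mazzeo and Pacard \cite{MP}; see \cite{KP} for necks in higher dimensions.

\section{Proof of the theorem}
We identify $\R^{n+1}\setminus\{0\}$ with $S^n\times\R$ by $X=e^z\theta$. A graph $z=u(\theta)$ is minimal if and only if
\begin{equation}\label{eq:M}
\M(u):=\Delta u-n-\N(u)=0,\qquad
\N(u):=\frac{\nabla^2u(\nabla u,\nabla u)}{1+|\nabla u|^2}.
\end{equation}
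The function $u$ itself does not occur in this equation, so the comparison principle applies. We write $\M_0=\Delta_0-\N_0$ for the minimal surface operator on $\R^n$. We fix $\alpha\in(0,1)$.

Recall that the catenoid $\Cat\subset\R^n\times\R$ consists of the two graphs $\pm f$ over $|x|\ge1$, where
\[
f(x)=\int_1^{|x|}\frac{ds}{\sqrt{s^{2n-2}-1}}=h-\Gamma(x)+O(|x|^{4-3n}),
\qquad \Gamma(x):=\frac{|x|^{2-n}}{n-2},
\]
and $h$ is a positive constant. Fix $1<R_1<R_2$ so close to $1$ that the \emph{band} $\Cat\cap\{|x|\le R_2\}$ is strictly stable. Hypersurfaces near the band are written as graphs along a transversal field which is vertical over $R_1\le|x|\le R_2$.

Let $\L$ be the linearization of $\M_0$ at $f$, which is also that at $-f$. It has no term of order zero. The coefficients of $\L-\Delta_0$ of second and first order are $O(|x|^{2-2n})$ and $O(|x|^{1-2n})$, respectively. For $s\in\R^n$, the function
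\[
J_s:=s\cdot x+f\,s\cdot Df=s\cdot x+O(|s|\,|x|^{1-n})
\]
is the variation of both ends under one infinitesimal rotation of $\Cat$, and so $\L J_s=0$.

Put $E:=C^{2,\alpha}(\{|x|=R_1\})$. For $g\in E$, let $K_g$ be the solution of $\L K_g=0$ on $|x|\ge R_1$ which has boundary value $g$ and tends to $0$. It exists since $h-f+x\cdot Df$ is a positive solution of order $|x|^{2-n}$. We have
\[
K_g=m(g)\Gamma+O(\|g\|\,|x|^{1-n}),
\]
where $m$ is a bounded linear functional vanishing on functions of mean zero.

Let $E_*\subset E$ consist of the functions orthogonal to the spherical harmonics of degree $0$ and $1$. We give $Y:=E_*\times E\times\R\times\R^n$ the maximum norm. For $y=(g^-,g^+,\zeta,\sigma)\in Y$, we consider the variations
\[
V^-:=K_{g^-},\qquad V^+:=K_{g^+}+\zeta+J_\sigma
\]
of the lower and the upper end. Let $\tilde V$ be the Jacobi field on the band with boundary values $V^\pm$, and set
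\[
\A y:=(\tilde V^--V^-,\ \tilde V^+-V^+)\big|_{|x|=R_1}.
\]

\begin{lemma}\label{lem:A}
The operator $\A\colon Y\to E\times E$ is an isomorphism.
\end{lemma}

\begin{proof}
It is a compact perturbation of $y\mapsto-(g^-,g^+)$, and hence has index zero. Suppose that $\A y=0$. By the maximum principle, $\tilde V=V^\pm$ over $R_1\le|x|\le R_2$. So these fields define a Jacobi field on all of $\Cat$, which we expand in spherical harmonics.

The components of degree $0$ and $1$ vanish on the lower end. They solve ordinary differential equations along the profile curve, and so vanish everywhere. In particular $\zeta=0$ and $\sigma=0$. A component of degree $l\ge2$ is $O(|x|^{2-n-l})$ at both ends. Horizontal translations give the positive solution $|x|^{1-n}$ of the equation of degree $1$. The maximum principle, applied to the quotient of the two, shows that the component vanishes. Thus $y=0$.
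\end{proof}

We next construct the spheres. Let $\rho>0$ be small, and set
\[
\e:=\rho^2,\qquad \delta:=\rho^{1/(n-1)},\qquad T:=\rho^{-1/n},\qquad
a:=\lceil\e^{-(n-1)/n}\rceil^{-1}.
\]
Until the end of Proposition \ref{prop:tree}, all constants depend only on $n$. The symbol $o(\cdot)$ refers to $\rho\to0$ and is uniform in the other data. Since $n\ge3$,
\begin{equation}\label{eq:scales}
\e\ll\e T\ll\e/\delta\ll a\ll\rho,\qquad a^2|\log\rho|\ll\e .
\end{equation}

Divide the faces of $[-1,1]^{n+1}$ into cubes of side $2a$ and project them radially to $S^n$. We obtain cells $C_i$, and we call the image $p_i$ of the centre of a cube the centre of $C_i$. Let $p_\circ$ be the image of a vertex of $[-1,1]^{n+1}$. Define $\ell_i\asymp\e$ by $\ell_i^{n-1}=n|C_i|/\omega$, where $\omega=|S^{n-1}|$. The Green function $G(\theta,p):=|\theta-p|^{2-n}/(n-2)$ of the conformal Laplacian satisfies
\[
\Delta G=\lambda G\quad(\theta\ne p),\qquad \int_{S^n}G=\omega/\lambda,\qquad
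\lambda:=n(n-2)/4.
\]

Let $D$ be any union of cells. Consider $\sum_{C_i\subset D}\ell_i^{n-1}G(\theta,p_i)$, omitting the term of a centre nearest to $\theta$. This sum has the following property.

\smallskip
\noindent(Q) \emph{It differs from $(n/\omega)\int_DG(\theta,\cdot)$ by $O(a^2|\log\rho|)$, the gradients differ by $O(a)$, and its Hessian is $O(|\log\rho|)$.}
\smallskip

\noindent Indeed, by the midpoint rule, a cell at distance $d\ge a$ contributes $O(a^{n+2}d^{-n})$, $O(a^{n+2}d^{-n-1})$ and $O(a^nd^{-n})$ to these three quantities. Each of the boundedly many nearer cells contributes $O(a^2)$, $O(a)$ and $O(1)$.

Let $D_\rho$ be the union of the cells with $\dist(p_i,p_\circ)<\rho$, and put $P:=-(n/\omega)\int_{D_\rho}G$. Then $|P|\le C\e$ and $|\nabla P|\le C_0\rho$. By Newton's formula for the potential of a ball,
\begin{equation}\label{eq:newton}
\nabla P(\exp_{p_\circ}s)=s+o(\rho)\qquad(|s|\le\rho/2).
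\end{equation}
Here, and in what follows, tangent spaces are identified with $\R^n$ by orthonormal frames. These are fixed at $p_\circ$ and at the centres, and at other points they are obtained from $p_\circ$ by radial parallel transport. We set $C_1:=2C_0+2$ and $\mu:=8C_1$.

A \emph{configuration} is a set of \emph{poles} $p_j\in S^n$ with sizes $\ell_j\asymp\e$, of one of the three types below. Types I and II depend on a size $\ell_0\asymp\e$ and a \emph{slope} $s\in\R^n$. They have a distinguished pole $p_0$ of size $\ell_0$, called the \emph{entrance}. All other poles are called \emph{exits}.
\begin{itemize}
\item Type 0. The exits are all the centres.
\item Type I, for $|s|\le\rho/2$. The entrance is $\exp_{p_\circ}s$, and the exits are the centres outside $D_\rho$.
\item Type II, for $\rho/32\le|s|\le C_1\rho$. The entrance is $p_\circ$. The exits are all the centres and one more point $p_*$, given by
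\[
p_*:=\exp_{p_\circ}(d\,s/|s|),\qquad
\ell_*^{n-1}:=\mu\ell_0^{n-1}=:|s|\,d^{n-1}.
\]
Note that $d\asymp\e/\delta$. We call $p_0$ and $p_*$ \emph{partners}.
\end{itemize}
At each pole we also prescribe $g_j\in E$ with $\|g_j\|\le\rho$, and we require $g_j\in E_*$ at the exits. Let $e_j=1$ at the exits and $e_0=-1$, and define
\[
U:=\sum_j\bigl(e_j+m(g_j)\bigr)\ell_j^{n-1}G(\cdot,p_j)-\frac n\lambda,
\qquad
\Omega:=S^n\setminus\bigcup_jB(p_j,R_1\ell_j).
\]
Then $\Delta U=n+\lambda U$ on $\Omega$. Let $U_j$ be $U$ without its $j$-th term, and put $z_j:=U_j(p_j)$ and $s_j:=\nabla U_j(p_j)$. We denote by $\e t$ the distance to the nearest pole, so that $C^{-1}\le t\le C/\rho$ on $\Omega$.

\begin{lemma}\label{lem:U}
We have $|z_j|\le C\e$, and on $\Omega$
\begin{equation}\label{eq:U}
|U|\le C\e,\quad |\nabla U|\le C(t^{1-n}+\rho),\quad
|\nabla^2U|\le C(\e^{-1}t^{-n}+|\log\rho|).
\end{equation}
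Moreover, $s_0=s+o(\rho)$. At the exits of type I, $s_j=\nabla P(p_j)+o(\rho)$. In the other types, $s_j=o(\rho)$ at the centres, and $s_*=s/\mu+o(\rho)$.
\end{lemma}

\begin{proof}
Apply (Q) to $D=S^n$, or to the complement of $D_\rho$ in type I. Together with the constant $-n/\lambda$, the centres then contribute $0$, respectively $P$, up to the errors in (Q) and the term of the nearest centre. A single pole at distance at least $\e t$ contributes $O(\e^{1-k}t^{2-n-k})$ to the $k$-th derivative. This proves \eqref{eq:U} and the bound for $z_j$.

The poles $p_0$ and $p_*$ are at distance at least $a/C$ from the centres that are poles. So they change the gradient at those centres by $O(a)$ only. In type I, the claim on $s_0$ is \eqref{eq:newton}. In type II, the term of $p_*$ has gradient $s+o(\rho)$ at $p_0$, and that of $p_0$ has gradient $s/\mu+o(\rho)$ at $p_*$.
\end{proof}

Near $p_j$, let $x$ denote normal coordinates divided by $\ell_j$. We set
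\[
W_j:=e_j(h-f)+J_{s_j}+K_{g_j},\qquad
Z_j:=W_j-(e_j+m(g_j))\Gamma-s_j\cdot x .
\]
Then $Z_j=O(|x|^{4-3n}+\rho|x|^{1-n})$. Take standard cut-off functions $\chi_j$, equal to $1$ on $B(p_j,c_0a)$ and supported in $B(p_j,2c_0a)$. The constant $c_0$ is so small that only the supports of partners meet. Our approximate solution is
\[
u_0:=U+\sum_j\chi_j\,\ell_jZ_j(x).
\]
It satisfies \eqref{eq:U} as well. In the region $t\le T$ around $p_j$, we have
\begin{equation}\label{eq:inner}
v:=\frac{u_0-z_j}{\ell_j}=W_j+F_j,\qquad
|D^kF_j|\le C\rho\delta\,t^{2-k}\quad(0\le k\le3).
\end{equation}
Indeed, $F_j$ is a sum of three terms. The first is the Taylor remainder of $U_j/\ell_j$, and here $|\nabla^2U_j|\le C(|\log\rho|+\rho/d)\le C\rho\delta/\e$. The second comes from the difference between $G$ and $\Gamma$, and is $O(\e^2t^{4-n})$. The third is the term $Z$ of a partner, which is $O(\delta^{3n-4}+\rho\delta^{n-1})$.

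We introduce the weight
\[
w:=\rho^{-1}t^{-n-1/2}+\rho .
\]
Around each point of $\Omega$, take the intersection of $\Omega$ with the ball of radius $\e t/2$ and rescale it to unit size. Let $\|\varphi\|$ be the supremum of the $C^{2,\alpha}$ norms of $\varphi$ on these sets. Let $\|\varphi\|_w$ be the supremum of the $C^{0,\alpha}$ norms divided by $w$. The pointwise bounds above and below also hold for the corresponding rescaled H\"older norms. For $U$, this follows by summing one more derivative of $G$.

\begin{lemma}\label{lem:error}
It holds that $\|\M(u_0)\|_w=o(1)$.
\end{lemma}

\begin{proof}
First let $t\ge T$. By \eqref{eq:U} and the decay of $Z_j$,
\[
|\M(u_0)|\le C\bigl(\e+\rho^{-2}t^{2-3n}+\rho^{-1}t^{-n-1}
+t^{-n}+|\log\rho|\,(t^{2-2n}+\rho^2)\bigr).
\]
Each term is $o(w)$. For the second term we use $\rho^{-1}T^{5/2-2n}=\rho^{1-5/(2n)}\to0$, and for the fourth we use $t\le C/\rho$.

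Next let $t\le T$. Here we must show that $\ell_j\M(u_0)=o(\rho\,t^{-n-1/2})$. Since $\rho\le t^{-n}$, we have $|Dv|\le Ct^{1-n}$ and $|D^2v|\le Ct^{-n}$. From $\Delta U=n+\lambda U$ and $\Delta_0Z_j=\Delta_0W_j$, we get
\[
\ell_j(\Delta u_0-n)=\Delta_0W_j+O(\e^2+\rho\delta^{n+1}),
\]
where the last term comes from a partner. By \eqref{eq:inner},
\[
\ell_j\N(u_0)=\N_0(W_j)+O(\e^2+\rho\delta\,t^{2-2n}).
\]
Finally, $J_{s_j}+K_{g_j}$ is annihilated by $\L$, and its first and second derivatives are $O(\rho)$ and $O(\rho t^{-n})$. Hence $\M_0(W_j)=O(\rho^2t^{-n})$. All these errors have the required order, because $t\le T\ll1/\delta$ and $2n-2\ge n+1$.
\end{proof}

Let $L$ be the linearization of $\M$ at $u_0$. It is uniformly elliptic and has no term of order zero. The next lemma provides a barrier for it.

\begin{lemma}\label{lem:barrier}
There is a function $b$ on $\Omega$ with $0\le b\le C\rho\e$ and $Lb\le-w$.
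\end{lemma}

\begin{proof}
We have
\begin{equation}\label{eq:L}
|(L-\Delta)\varphi|\le C\bigl(|\nabla u_0|^2|\nabla^2\varphi|
+|\nabla u_0|\,|\nabla^2u_0|\,|\nabla\varphi|\bigr).
\end{equation}
Together with \eqref{eq:U} and $\Delta U=n+\lambda U$, this gives
\[
L(-\rho U)\le-2\rho+C\rho^{-1}t^{2-3n}+o(w).
\]
Integrating an ordinary differential equation twice from infinity, we find a radial function $\beta=O(|x|^{3/2-n})$ on $|x|\ge R_1$ with $\L\beta=-|x|^{-n-1/2}$. Put $\beta_j:=\rho\e\chi_j\beta(x)$. We claim that, for some $c>0$,
\begin{equation}\label{eq:beta}
\sum_jL\beta_j\le-c\rho^{-1}t^{-n-1/2}+o(w).
\end{equation}

At distance at least $c_0a$ from $p_j$, we have $L\beta_j=o(\rho)$, since $\rho^{-1}(\e/a)^{n+1/2}=o(\rho)$. For the same reason, \eqref{eq:beta} holds where $\e t\ge c_0a$.

Where $\chi_j=1$, we compare $L$ with the rescaled operator $\ell_j^{-2}\L$ centred at $p_j$. Their coefficients of second order differ by $o(1)$, and those of first order by $o(1/(\e t))$. For $t\ge T$ this follows from \eqref{eq:L}, as both operators are that close to $\Delta$. For $t\le T$ it follows from \eqref{eq:inner}, provided that $p_j$ is the nearest pole. In both cases
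\[
L\beta_j=-\rho\e\,\ell_j^{-2}|x|^{-n-1/2}+o(w).
\]
In the remaining case, $t\le T$ and $p_j$ is the partner of the nearest pole. Then
\[
|L\beta_j|\le C\rho^{-1}(\delta^{n+1/2}+\delta^{n-1/2}t^{1-2n})=o(w).
\]
This proves \eqref{eq:beta}. Now $b:=C_2\rho\e-\rho U+C_3\sum_j\beta_j$ has the desired properties, if we choose first $C_3$ and then $C_2$ large.
\end{proof}

\begin{proposition}\label{prop:sheet}
For small $\rho$, there is a unique solution $u$ of $\M(u)=0$ on $\Omega$ with $u=u_0$ on $\partial\Omega$. It depends continuously on $s$ and the $g_j$, and satisfies
\[
|u|\le C\e,\qquad|\nabla u|\le C,\qquad|\nabla^2u|\le C/\e .
\]
Near each pole, it holds in $C^{2,\alpha}(\{R_1\le|x|\le R_2\})$ that
\begin{equation}\label{eq:sheet}
(u-z_j)/\ell_j=W_j+o(\rho).
\end{equation}
On $|x|=R_1$, the function $(u-z_j)/\ell_j-g_j$ is bounded in $C^3$.
\end{proposition}

\begin{proof}
Note that $(\e t)^2w\le C\rho\e$. By Lemma \ref{lem:barrier} and the Schauder estimates, the Dirichlet problem for $L$ is solvable, and $\|\varphi\|\le C\rho\e\|L\varphi\|_w$ when $\varphi=0$ on $\partial\Omega$.

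Write $\M(u_0+\varphi)=\M(u_0)+L\varphi+Q(\varphi)$. If $\|\varphi\|\le\rho\e$, then $|\nabla\varphi|\le C\rho/t$ and $|\nabla^2\varphi|\le C/(\rho t^2)$. Therefore
\begin{align*}
|Q(\varphi)|&\le C\bigl((t^{1-n}+\rho)|\nabla\varphi||\nabla^2\varphi|
+|\nabla^2u_0||\nabla\varphi|^2\bigr)\\
&\le C\bigl(t^{-n-2}+\rho t^{-3}+\rho^2|\log\rho|\bigr)=o(w).
\end{align*}
In the same way, $\|Q(\varphi)-Q(\varphi')\|_w\le o(1)\|\varphi-\varphi'\|/(\rho\e)$ on this ball. By Lemma \ref{lem:error} and the contraction principle, there is a solution $u=u_0+\varphi$ with $\|\varphi\|=o(\rho\e)$.

Uniqueness follows from the comparison principle. Continuity follows from the implicit function theorem, after we identify nearby domains by diffeomorphisms. The other assertions follow from \eqref{eq:U} and \eqref{eq:inner}.
\end{proof}

We call the graph of $u$ a \emph{sheet}. We now join infinitely many sheets together.

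\begin{proposition}\label{prop:tree}
There are constants $\rho_*,c_1,C_4>0$ with the following property. Suppose that
\[
0<\rho_0\le\rho_*,\qquad \rho_k/2\le\rho_{k+1}\le\rho_k,\qquad
\sum_k\rho_k^2\le1,
\]
and put $\tau_k:=\sum_{i<k}\rho_i$ and $k':=\max(k-2,0)$. Then there is a simply connected minimal hypersurface $M=\bigcup_{k\ge0}M_k$, immersed with bounded image, such that each $M_k$ is compact, and on $M_k$
\begin{equation}\label{eq:tree}
r\ge c_1\tau_{k'},\qquad |A|\le C_4\,\rho_{k'}^{-2}.
\end{equation}
Moreover, $\Vol M_k\le C\rho_k^{-2n(k+1)}$.
\end{proposition}

\begin{proof}
We first define a rooted tree of configurations, using $\rho=\rho_k$ in generation $k$. The root has type 0. Each exit $p_j$ of a configuration of generation $k$ has one child, whose entrance has size $\ell_j$. The child has type II if the parent has type I and $|\nabla P(p_j)|>\rho_k/8$. Otherwise it has type I. Thus no two consecutive configurations have type II, and all sizes in generation $k$ are comparable to $\rho_k^2$.

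To each edge $e$ leaving generation $k$ we assign an unknown
\[
y_e=(g^-,g^+,\zeta,\sigma)\in Y,\qquad\|y_e\|\le\rho_k/16 .
\]
We prescribe $g^-$ at the exit $p_j$ of the parent and $g^+$ at the entrance of the child. We give the child the slope $s:=s_j+\sigma$.

These slopes are admissible, by Lemma \ref{lem:U} and induction on $k$. In fact, if the child has type I, then $|s_j|\le\rho_k/8+o(\rho_k)$; for $p_j=p_*$ this is due to $\mu=8C_1$. Hence $|s|\le\rho_k/4\le\rho_{k+1}/2$. If the child has type II, then
\[
\rho_{k+1}/32\le|s|\le(C_0+1)\rho_k\le C_1\rho_{k+1}.
\]
So Proposition \ref{prop:sheet} gives a sheet at each vertex.

We place the sheets inductively. Move the child by the orthogonal transformation which takes its entrance and frame to $p_j$ and its frame. Then add a constant to its function $u$, which is a homothety of $\R^{n+1}$, so that
\[
z_0(\text{child})=z_j(\text{parent})+\ell_j(2h+\zeta).
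\]
Here the values $z_j$ include the constants already added. We use the coordinates $x$ and $(z-z_j)/\ell_j-h$. By \eqref{eq:sheet} and Lemma \ref{lem:U}, the two sheets are given over $R_1\le|x|\le R_2$ by
\[
-f+J_{s_j}+V^-+o(\rho_k),\qquad f+J_{s_j}+V^++o(\rho_k),
\]
where $V^\pm$ correspond to $y_e$.

In these coordinates, a constant multiple of the ambient metric differs from the Euclidean metric by $O(\rho_k^2)$, together with its derivatives, on bounded sets. Since the band is strictly stable, the implicit function theorem gives a minimal hypersurface near it which has the same boundary values as the two sheets over $|x|=R_2$. We call it the \emph{neck}. It agrees with the solution of the linearized problem up to $O(\rho_k^2)$.

Let $\Phi_e\in E\times E$ be the difference between the neck and the two sheets over $|x|=R_1$. The terms $J_{s_j}$ are the restrictions of a single Jacobi field on $\Cat$, so they cancel in this difference. We obtain
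\[
\Phi_e=\A y_e+\mathcal R_e,\qquad\|\mathcal R_e\|=o(\rho_k).
\]
The term $\mathcal R_e$ depends continuously on finitely many of the unknowns. It is bounded in $C^3$, because both $\Phi_e+(g^-,g^+)$ and $\A y_e+(g^-,g^+)$ are, by Proposition \ref{prop:sheet} and interior regularity.

By Lemma \ref{lem:A}, if $\rho_*$ is small, then $(y_e)\mapsto(-\A^{-1}\mathcal R_e)$ maps the product of the balls $\|y_e\|\le\rho_k/16$ into itself. This map is continuous in the product topology, and its image lies in a product of compact sets. The Schauder--Tychonoff theorem gives a fixed point, at which every $\Phi_e$ vanishes. By the comparison principle, each neck then coincides with its two sheets over $R_1\le|x|\le R_2$.

Thus the sheets and necks form a smooth minimal hypersurface $M$. It is a tree of punctured $n$-spheres joined along $(n-1)$-spheres, and hence is simply connected. Let $M_k$ be the union of the sheets of generation $k$ and the necks at their exits. The constants added to a parent and to its child differ by $O(\rho_k^2)$. So $|z|\le C\sum_k\rho_k^2\le C$ on $M$, and $M$ is bounded.

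It follows from Proposition \ref{prop:sheet} that $|A|\le C\rho_k^{-2}$ on $M_k$, and that the sheets and necks have bounded volume. A sheet of generation $k$ has $O(\rho_k^{-2(n-1)})$ exits. This gives the bounds for the curvature and the volume.

Finally, we measure $r$ from a point of the root sheet. A path from there to $M_k$ crosses a sheet of each generation $i=1,\dots,k-1$ from its entrance to an exit. If that sheet has type I, the projection of the crossing to $S^n$ has length at least $\rho_i/4$. Of two consecutive sheets, at least one has type I. So the length of the path is at least $c\sum_{i=2}^{k-1}\rho_i\ge c_1\tau_{k'}$.
\end{proof}

\begin{proof}[Proof of the theorem]
A dilation by $\Lambda$ turns the bound $|A|\le\Lambda\kappa(\Lambda r)$ into $|A|\le\kappa(r)$. So we may replace $\kappa(r)$ by $\Lambda\kappa(\Lambda r)$ with $\Lambda$ large. Then the nonincreasing function
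\[
\psi_0(\tau):=\bigl(C_4/\kappa(c_1\tau)\bigr)^{1/2}
\]
has $\psi_0(0)$ and $\int_0^\infty\psi_0$ as small as we wish.

Let $\psi$ solve $\psi'=\psi_0-\psi$ with $\psi(0)=\psi_0(0)$. Then
\[
\psi\ge\psi_0,\qquad-\tfrac12\le\psi'\le0,\qquad
\int_0^\infty\psi=\psi_0(0)+\int_0^\infty\psi_0 .
\]
Define $\tau_0:=0$, $\rho_k:=\psi(\tau_k)$ and $\tau_{k+1}:=\tau_k+\rho_k$. We have $\rho_k/2\le\rho_{k+1}\le\rho_k$ and
\[
\sum_k\rho_k^2\le2\sum_k\rho_{k+1}(\tau_{k+1}-\tau_k)\le2\int_0^\infty\psi\le1 .
\]
Since $\psi$ is positive and continuous, $\tau_k\to\infty$. Hence the hypersurface given by Proposition \ref{prop:tree} is complete. By \eqref{eq:tree}, on $M_k$ it holds that
\[
|A|\le C_4\,\psi_0(\tau_{k'})^{-2}=\kappa(c_1\tau_{k'})\le\kappa(r).
\]

If $B_r$ meets $M_k$, then $k'\rho_{k'}\le\tau_{k'}\le r/c_1$ and $\rho_{k'}\ge\psi_0(r/c_1)$. Therefore
\[
k\le2+Cr\kappa(r)^{1/2},\qquad\log(1/\rho_k)\le C\log(2+\kappa(r)).
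\]
The estimate for $\Vol B_r$ now follows from that for $\Vol M_k$.
\end{proof}

\begin{remark}\label{rem:vol}
A complete manifold with $\int^\infty r\,dr/\log\Vol B_r=\infty$ is stochastically complete \cite[Theorem 9.1]{G}. On such a manifold, every $C^2$ function $\varphi$ which is bounded above satisfies $\inf\Delta\varphi\le0$ \cite{PRS1}. Taking $\varphi=|X|^2$, we see that no bounded example has $\log\Vol B_r=O(r^2\log r)$. In particular none satisfies \eqref{eq:gauss}. The volume growth in the theorem is therefore optimal up to a factor $(\log r)^{1+\eta}$ in $\log\Vol B_r$.
\end{remark}

The corresponding problem for the curvature remains open.

\begin{question}
What is the infimum of the exponents $p$ for which there is a complete bounded minimal hypersurface in $\R^{n+1}$, $n\ge3$, with $|A|=O(r^p)$?
\end{question}

By the theorem, the infimum is at most $2$. The following shows that it is larger than the exponent $1$ given by the Omori--Yau principle.

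\begin{proposition}\label{prop:lower}
A complete minimal immersion $X\colon M^n\to\R^{n+1}$ with $|A|\le C(1+r)^p$ for some $p<1+1/n$ is unbounded.
\end{proposition}

\begin{proof}
Suppose that $X$ is bounded. We may assume that $p>1$. For small $\vartheta>0$, let $x$ be a maximum point of $|X|^2-\vartheta\log(1+r)$, and put $\varrho:=1/(1+r(x))$. As $\vartheta\to0$, we have $|X(x)|\to\sup|X|$. This supremum is not attained, so $\varrho\to0$. On the intrinsic ball $B(x,4\varrho)$,
\begin{equation}\label{eq:max}
|X|^2\le|X(x)|^2+4\vartheta\varrho^2,\qquad|A|\le1/c,
\end{equation}
where $c$ is a fixed multiple of $\varrho^p$. Set $\nu:=X(x)/|X(x)|$. The harmonic function
\[
H:=|X(x)|+\frac{2\vartheta\varrho^2}{|X(x)|}-X\cdot\nu
\]
is positive on this ball, and $H(x)\le C\varrho^2=o(c)$.

The Ricci curvature on the ball is at least $-c^{-2}$. Hence the gradient estimate of Cheng and Yau \cite{CY} gives $|\nabla H|\le CH/c$ at distance at least $c$ from its boundary. Consequently:

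\smallskip
\noindent$(*)$ \emph{If $q\in B(x,3\varrho)$ and $H(q)=o(c)$, then a neighbourhood of $q$ is a graph of slope $o(1)$ over the disc of radius $2c$ in $\nu^\perp$ centred at the projection of $q$.}
\smallskip

Choose $\gamma>0$ with $p(n+\gamma)<n+1+\gamma$, and then $\xi\in(0,1)$ with $\xi^\gamma<1/4$. For a positive harmonic function on a Euclidean ball of radius $R$, the values within distance $(1-\xi)R$ of the centre are at most $2\xi^{1-n}$ times the value at the centre. The minimal surface equation has divergence form, and its coefficients tend to those of the Laplacian as the gradient tends to $0$. By Moser's Harnack inequality and compactness, there is $\eta>0$ such that the same bound holds, with the constant $\xi^{1-n-\gamma}$, for its positive solutions with gradient at most $\eta$.

Let $R\le\varrho$ be maximal such that $M$ contains a graph through $x$ of slope at most $\eta$ over the disc $\{|y|<R\}\subset\nu^\perp$. By $(*)$, we have $R\ge2c$. As a function of $y$, $H$ is a positive solution of the minimal surface equation. We iterate the above Harnack bound along a radius, on balls tangent to the boundary. For $|y|=R-c$ this gives
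\[
H\le C\varrho^2(\varrho/c)^{n-1+\gamma}=o(c).
\]
Applying $(*)$ at all these points, we extend the graph over $\{|y|<R+c\}$. The local extensions agree, since any two of the discs that meet do so in a convex set which meets $\{|y|<R\}$. Hence $R=\varrho$.

By the minimum principle, there is a point of the graph with $|y|=\varrho/2$ and $H\le H(x)$. At this point $X\cdot\nu\ge|X(x)|$, and so $|X|^2\ge|X(x)|^2+\varrho^2/4$. This contradicts \eqref{eq:max} for small $\vartheta$.
\end{proof}

\end{document}
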